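\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ex}{\operatorname{ex}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem*{quest}{Question}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Absolutely Continuous Spectrum in a Prescribed Set]{Almost Periodic Schr\"odinger Operators with Absolutely Continuous Spectrum in a Prescribed Set}
\author{Claude}
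\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed semibounded set of finite gap length contains the spectrum of a limit-periodic Schr\"odinger operator with purely absolutely continuous spectrum, and that this spectrum can be made to fill the set up to arbitrarily small Lebesgue measure. The frequencies may be confined to any dense subgroup of $\R$, so the potential can instead be taken quasi-periodic with a prescribed frequency vector. In particular, there are such operators whose spectrum has no nonempty subset that is homogeneous in the sense of Carleson. The proof rests on an inverse spectral theorem that produces almost periodic reflectionless potentials and assumes neither homogeneity nor the Widom condition.
\end{abstract}

\maketitle

\section{Introduction}

The operators considered in this paper act in $L^2(\R)$ by
\[
H_V\phi=-\phi''+V\phi,
\]
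with a bounded continuous potential $V:\R\to\R$. Our subject is the shape of $\sigma(H_V)$ when $V$ is almost periodic and $H_V$ has absolutely continuous (a.c.) spectrum. Inverse spectral theory in this regime customarily assumes that the spectrum has a definite size near each of its points. We will show that no closed set of finite gap length is too thin to contain such a spectrum. We first fix terminology.

\begin{defi}
Let $\Gamma$ be a subgroup of $\R$. We call $V$ \emph{almost periodic with frequencies in $\Gamma$} if it is a uniform limit of finite sums $\sum_{\gamma\in\Gamma}c_\gamma e^{2\pi i\gamma x}$. Its \emph{hull} is the uniform closure of its translates. If $\Gamma=\Z[1/2]$, then $V$ is \emph{limit-periodic}. If $\Gamma$ is generated by the rationally independent entries of $\alpha\in\R^d$, then $V(x)=f(x\alpha)$ with $f\in C(\T^d)$, where $\T=\R/\Z$, and $V$ is \emph{quasi-periodic}.

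We call $V$ \emph{reflectionless} if the diagonal Green function of $H_V$ obeys $\Re G(x,x;E+i0)=0$ for every $x$ and almost every $E\in\sigma(H_V)$. A nonempty closed set $K\subseteq\R$ which is bounded below has \emph{finite gap length} if $|[\min K,\infty)\setminus K|<\infty$. Here $|\cdot|$ is Lebesgue measure.
\end{defi}

\begin{theorem}\label{t:main}
Let $K$ have finite gap length, let $\Gamma$ be a dense subgroup of $\R$, and let $\varepsilon>0$. There is an almost periodic $V$ with frequencies in $\Gamma$ such that
\[
\sigma(H_V)\subseteq K,\qquad |K\setminus\sigma(H_V)|<\varepsilon,
\]
and every potential in the hull of $V$ is reflectionless and has purely absolutely continuous spectrum.
\end{theorem}

Following Carleson \cite{Ca}, a set $S\subseteq \R$ is \emph{homogeneous} if there are $\tau,\delta_0>0$ such that $|S\cap(x-\delta,x+\delta)|\ge\tau\delta$ whenever $x\in S$ and $0<\delta\le\delta_0$.

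\begin{coro}\label{c:nohom}
There is a limit-periodic $V$ such that $H_V$ has purely absolutely continuous spectrum and no nonempty subset of $\sigma(H_V)$ is homogeneous. For every rationally independent $\alpha\in\R^d$, $d\ge2$, there is also a quasi-periodic example with frequency vector $\alpha$.
\end{coro}

\begin{proof}
By Theorem~\ref{t:main}, it suffices to find a set $K$ of finite gap length with no nonempty homogeneous subset. Fix an integer $s\ge1$ and split a compact interval $I$ into $4s+1$ equal parts. Let $U_0(I)$ be the interior of $I$, and let $U_{n+1}(I)$ be the union of the sets $U_n(I')$ over the $4s$ non-central parts $I'$. Then $U_n(I)$ is open and $|U_n(I)|\to0$.

Suppose that $S$ is homogeneous with $\tau=\delta_0=1/s$, that $|I|\le1/s$, and that $S\cap U_n(I)=\emptyset$. We claim that $|S\cap I|=0$. This is clear for $n=0$. For $n>0$, induction shows that $S$ is null in the non-central parts. A point of $S$ in the central part would then violate homogeneity with $\delta=|I|/3$, which proves the claim.

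Now, for each $s\ge1$ and $i\ge0$, remove from $[0,\infty)$ a set $U_n([i/s,(i+1)/s])$ of measure at most $2^{-s-i}$. What remains has finite gap length. Each of its homogeneous subsets is null, and hence empty.
\end{proof}

\noindent\textit{Remark.} The loss of measure in Theorem~\ref{t:main} is unavoidable. The reflectionless potentials with spectrum $[0,1]\cup[b,\infty)$ are periodic, with a period that is a nonconstant continuous function of $b$. Their frequencies therefore cannot lie in a given countable group for all $b$. We do not determine which sets are exactly equal to a purely a.c.\ almost periodic spectrum.
\bigskip

The background to these results is as follows. Sodin and Yuditskii \cite{SY} proved that all reflectionless potentials with a homogeneous spectrum of finite gap length are almost periodic. Gesztesy and Yuditskii \cite{GY} proved that their spectral measures are purely a.c. The theory extends to Widom domains with the direct Cauchy theorem; see \cite{VY,DY} and, for recent work, \cite{DLS}. Beyond that class almost periodicity can fail, which gives counterexamples to the Kotani--Last conjecture \cite{VY,DY}; Avila \cite{Av} found counterexamples by other means. In the opposite direction, Fillman and Lukic \cite{FL} showed that the limit-periodic potentials of Pastur and Tkachenko \cite{PT} have homogeneous spectrum. They then raised the following problem.

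\begin{quest}
How does the presence of a.c.\ spectrum constrain the spectrum of an almost periodic operator as a set? In particular, does it force homogeneity?
\end{quest}

The closest earlier result is due to Avila, Last, Shamis and Zhou \cite{ALSZ} and concerns the discrete setting. For suitable Liouville frequencies, the subcritical almost Mathieu operator has a spectrum which is neither homogeneous nor of Widom type. Theorem~\ref{t:main} addresses the general question: every set of finite gap length is, up to small measure, such a spectrum, whatever dense group of frequencies is prescribed.

The proof of Corollary~\ref{c:nohom} shows that one cannot obtain Theorem~\ref{t:main} by applying \cite{SY} to a subset of $K$. We need an inverse theorem under hypotheses which can be achieved inside any set.

\begin{defi}
Let $\K$ be the class of closed sets $\Sigma\subseteq[0,\infty)$ for which $\Sigma^c:=[0,\infty)\setminus\Sigma$ has finite measure. We call $\Sigma\in\K$ \emph{thick} if
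\[
\Lambda(r):=\inf_{x\in\Sigma}\int_{\Sigma\cap(x-1,x+1)}\frac{dt}{|t-x|+r}
\qquad\text{obeys}\qquad
\lim_{r\downarrow0}\frac{\Lambda(r)}{\log\log(1/r)}=\infty .
\]
(For a homogeneous set, $\Lambda(r)$ is comparable to $\log(1/r)$.) As in \cite{PR}, $\Sigma$ is \emph{weakly homogeneous} if $\limsup_{r\downarrow0}r^{-1}|\Sigma\cap(x-r,x+r)|>0$ for every $x\in\Sigma$.

Write $\Sigma=[E_0,\infty)\setminus\bigcup_l(a_l,b_l)$. The \emph{order} of the gap $(a_l,b_l)$ is the least integer $m\ge1$ with $b_l-a_l\ge2^{-m}$ and $b_l\le2^m$. A thick set has a Martin measure $\rho_\Sigma$ (Lemma~\ref{l:martin}), which plays the role of the density of states. The \emph{label} of the $l$th gap is $\kappa_l=\rho_\Sigma([0,a_l])$. The labels are \emph{tame} if there is $A$ such that, for all large $m$, the labels of all gaps of order at most $m$ are integer combinations of at most $m^A$ real numbers (which may depend on $m$), with coefficients bounded by $\exp(m^A)$.
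\end{defi}

\begin{theorem}\label{t:inverse}
If $\Sigma\in\K$ is thick and has tame labels, then $\Sigma=\sigma(H_V)$ for an almost periodic $V$ with frequencies in the group generated by the labels. Every potential in the hull of $V$ is reflectionless. If $\Sigma$ is also weakly homogeneous, they all have purely absolutely continuous spectrum.
\end{theorem}

To prove this, we choose the phases on the isospectral torus at random. Absolute summability over the gaps, which is what the Widom condition provides, can then be replaced by square summability. The model is the theory of random trigonometric series of Salem and Zygmund \cite{SZ}.

Two other ideas have precedents. Poltoratski and Remling \cite{PR} showed that divergence of $\int_\Sigma|t-x|^{-1}dt$ near $x$ excludes point masses of reflectionless measures, and Lemma~\ref{l:herglotz}(b) is a quantitative form of their result. Adjusting harmonic measures by small changes of a set is familiar for finite unions of intervals; see, for instance, Totik \cite{To}.

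Section~\ref{sec:herglotz} contains estimates for Herglotz functions and Martin functions of thick sets. In Section~\ref{sec:torus}, we combine them with concentration of measure to prove Theorem~\ref{t:inverse}. Section~\ref{sec:thick} finds thick subsets of an arbitrary $K$, and Section~\ref{sec:labels} describes how the labels respond when a small piece of a set is deleted. Theorem~\ref{t:main} is proved in Section~\ref{sec:proof}.

\section{Herglotz Functions on Thick Sets}\label{sec:herglotz}

Throughout the paper, $C$ and $c$ denote positive constants which depend only on an upper bound for the measure of the complement in $[0,\infty)$ of the set under discussion.

In this section $\Sigma\in\K$ is thick. We put $\eta(y)=e^{-\Lambda(y)/6}$, so that
\begin{equation}\label{eq:eta}
\eta(y)=O\big((\log 1/y)^{-A}\big)\quad\text{as } y\downarrow0,\text{ for every }A.
\end{equation}
We number the gaps by nondecreasing order and let $N(m)$ be the number of gaps of order at most $m$. Thus $N(m)\le C2^m$.

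Let $\G(\Sigma)$ consist of the functions
\[
G(z)=\frac1{2\sqrt{-z}}\exp\left(\int_0^\infty\frac{\xi(t)-\frac12}{t-z}\,dt\right),
\qquad 0\le\xi\le1,\quad \xi=\tfrac12\text{ on }\Sigma .
\]
These are Herglotz functions with boundary argument $\pi\xi$, where $\xi=0$ on $(-\infty,0)$. By weak compactness, $\G(\Sigma)$ is closed under locally uniform limits in $\C_+$. Moreover,
\begin{equation}\label{eq:far}
\big|\log\big(2\sqrt{-z}\,G(z)\big)\big|\le \frac{|\Sigma^c|}{2\dist(z,[0,\infty))}.
\end{equation}
In particular, $|G(x+i)|$ is comparable to $(1+|x|)^{-1/2}$, and $G(z)=\int(s-z)^{-1}d\nu(s)$ for a positive measure $\nu$.

\begin{lemma}\label{l:herglotz}
Let $G\in\G(\Sigma)$ and $0<y\le1/2$.
\begin{enumerate}[\rm(a)]
\item For $n\ge0$, we have $\int_n^{n+1}|G(t+iy)|\,dt\le C(1+n)^{-1/2}\log(1/y)$.
\item If $x\ge0$ and $\dist(x,\Sigma)\le(2+|\Sigma^c|)y$, then $y|G(x+iy)|\le C(1+x)^{-1/2}\eta(y)$.
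\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have
\[
|G(t+iy)-G(t+i)|\le\int\frac{d\nu(s)}{|s-t-iy|\,|s-t-i|}.
\]
The integral of the right-hand side over $t\in[n,n+1]$ is at most $C\log(1/y)\Im G(n+i)$. Now apply \eqref{eq:far}.

(b) By the Schwarz--Pick lemma, $|G|$ takes comparable values at points a bounded hyperbolic distance apart. We may therefore assume $x\in\Sigma$. The exponential representation of $G$ gives
\[
\log\frac{|G(x+iy)|}{|G(x+i)|}=\int_\R\xi(t)p(t-x)\,dt,
\qquad p(s)=\frac{s(1-y^2)}{(s^2+y^2)(s^2+1)} .
\]
The kernel $p$ is odd, it is positive for $s>0$, and $\int_0^\infty p=\log(1/y)$. Since $0\le\xi\le1$ and $\xi=\frac12$ on $\Sigma$, the integral is at most $\log(1/y)-\frac12\int_\Sigma|p(t-x)|\,dt$. For $y\le|s|\le1$ we have $|p(s)|\ge\frac38(|s|+y)^{-1}$. Hence $\frac12\int_\Sigma|p(t-x)|\,dt\ge\frac3{16}(\Lambda(y)-2)$, and the claim follows.
\end{proof}

The next estimate is our substitute for the Widom condition.

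\begin{lemma}\label{l:l2}
There are numbers $\beta_m>0$, $m\ge0$, with $\beta_m=O(m^{-A})$ for every $A$, such that the following holds. If $G\in\G(\Sigma)$ and its measure $\nu$ vanishes on a family $\mathcal L$ of gaps of order greater than $m$, then
\[
\sum_{l\in\mathcal L}\left(\int_{a_l}^{b_l}|G(t)|\,dt\right)^2\le\beta_m^2 .
\]
\end{lemma}

\begin{proof}
Let $T_k$ be the set of points $t$ in the gaps of $\mathcal L$ for which $k$ is the least positive integer with $2^{-k}\le\dist(t,\Sigma)$. For $t\in T_k$ and $y=2^{-k}$,
\[
|G(t)-G(t+iy)|\le\int\frac{y\,d\nu(s)}{|s-t|\,|s-t-iy|}\le\sqrt2\,\Im G(t+iy).
\]
Thus $|G(t)|\le3|G(t+iy)|$.

Each gap meets $T_k$ in a set of measure at most $C2^{-k}$. By Lemma~\ref{l:herglotz}(b),
\[
I_{l,k}:=\int_{T_k\cap(a_l,b_l)}|G(t+i2^{-k})|\,dt\le C(1+a_l)^{-1/2}\eta(2^{-k}).
\]
Let $\mathcal N_k$ be the set of integers $n$ such that $[n,n+1)$ meets $T_k$. We apply Cauchy--Schwarz in $k$. We then bound one factor of $I_{l,k}^2$ as above, and sum the other using Lemma~\ref{l:herglotz}(a). This gives
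\[
\sum_{l\in\mathcal L}\left(\int_{a_l}^{b_l}|G|\right)^2
\le C\sum_kk^2\sum_{l}I_{l,k}^2
\le C\sum_kk^3\eta(2^{-k})\sum_{n\in\mathcal N_k}\frac1{1+n}.
\]
A gap which meets $T_k$ has length at least $2^{-k}$. So $\#\mathcal N_k\le C2^k$, and the last sum is at most $Ck$. If $k\le m/2$, such a gap must have $b_l>2^m$, because its order exceeds $m$. In that case the last sum is at most $C2^{k-m}\le C2^{-m/2}$. By \eqref{eq:eta}, we may take
\[
\beta_m^2=C2^{-m/2}\sum_{k\ge1}k^3\eta(2^{-k})+C\sum_{k>m/2}k^4\eta(2^{-k}).\qedhere
\]
\end{proof}

We will often use Harnack's inequality in the following form: if $u\ge0$ is harmonic in $\C_+$, then
\begin{equation}\label{eq:harnack}
\frac{\Im z}{1+|z|^2}\,u(i)\le u(z)\le\frac{1+|z|^2}{\Im z}\,u(i).
\end{equation}
For an interval $I$ with midpoint $x_I$, write $z_I=x_I+i|I|$ and $\Omega_I=\{z:|z-x_I|<2|I|\}$. Area measure is denoted by $dA$.

\begin{lemma}\label{l:riesz}
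Let $u\ge0$ be harmonic in $\C\setminus\R$ and continuous in $\Omega_I$, with $u(\bar z)=u(z)$. Then
\[
\int_{\Omega_I}u\,dA\le C|I|^2u(z_I).
\]
If $u$ is also subharmonic in $\Omega_I$, with Riesz measure $\nu=\frac1{2\pi}\Delta u$, then
\[
\nu(I)\le Cu(z_I)\qquad\text{and}\qquad \nu(Y)\ge c\,\frac{|Y|}{|I|}\,u(z_I)
\]
for every Borel set $Y\subseteq I$ on which $u$ vanishes.
\end{lemma}

\begin{proof}
By scaling, we may assume $I=[-\frac12,\frac12]$. The Poisson representation of $u$ in $\C_+$ shows that $\int_{-2}^2u(x+iy)\,dx\le Cu(i)$ for $0<y\le2$. This proves the first bound. The second follows by testing $\Delta u$ against a smooth cutoff function.

The Poisson representation also shows that $u(x+iy)/y$ is nonincreasing in $y$. In a smaller disk, $u$ is the logarithmic potential of $\nu$ plus a symmetric harmonic function. Hence, by Fatou's theorem, $\partial_yu(x+iy)\to\pi\nu'(x)$ for almost every $x\in I$, where $\nu'$ is the density of the a.c.\ part of $\nu$. For almost every $x\in Y$ we obtain
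\[
\pi\nu'(x)=\lim_{y\downarrow0}\frac{u(x+iy)}y\ge u(x+i)\ge cu(i).\qedhere
\]
\end{proof}

Let $\Sigma_N=[E_0,\infty)\setminus\bigcup_{l\le N}(a_l,b_l)$. Since $\Sigma$ has no isolated points, this is a finite-gap set with nondegenerate bands. Put
\[
w(z)=\frac1{2\sqrt{E_0-z}}\prod_{l\le N}\frac1{\sqrt{(z-a_l)(z-b_l)}} .
\]
We use the branch analytic in $\C\setminus\Sigma_N$ with $w(z)\sim z^{-N}/(2\sqrt{-z})$; it is real in the gaps. For any $\mu_l\in[a_l,b_l]$, the function $w(z)\prod_l(z-\mu_l)$ belongs to $\G(\Sigma)$. It is classical that there are $c_l\in(a_l,b_l)$ such that
\[
\Phi_N(z)=w(z)\prod_{l\le N}(z-c_l)
\]
has zero integral over each of the $N$ gaps.

The following lemma constructs the Martin function. See \cite{SY,EL} for the general theory.

\begin{lemma}\label{l:martin}
There is a unique continuous function $M_\Sigma$ on $\C$ which vanishes on $\Sigma$, is harmonic elsewhere, and obeys $M_\Sigma(z)-\Re\sqrt{-z}\to0$ as $z\to\infty$. It is nonnegative, symmetric, subharmonic, and nondecreasing in $|\Im z|$. The measure $\rho_\Sigma=\frac1{2\pi}\Delta M_\Sigma$ is supported on $\Sigma$, has no atoms, and gives mass at most $C$ to each unit interval.

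If thick sets $\Sigma^{(n)}$ decrease to $\Sigma$, then $M_{\Sigma^{(n)}}\uparrow M_\Sigma$ uniformly, and $\rho_{\Sigma^{(n)}}(I)\to\rho_\Sigma(I)$ for every bounded interval $I$.
\end{lemma}

\begin{proof}
Uniqueness, and monotonicity with respect to the set, follow from the maximum principle.

For $\Sigma_N$, the required function is $M_N(z)=\Re\int_z^{E_0}\Phi_N$. It satisfies $\partial_yM_N=\Im\Phi_N>0$ in $\C_+$. Integrating \eqref{eq:far} along vertical rays gives
\[
|M_N(z)-\Re\sqrt{-z}|\le C|z|^{-1/2}\log(2+|z|)
\]
for $\Im z\ge1$, and also for $\Re z\le-1$. Near the positive axis we have $0\le M_N(x+iy)\le M_N(x+i)$ for $|y|\le1$. So the asymptotic condition holds uniformly in $N$. The functions $M_N$ thus increase to a finite limit $M$, which is harmonic off $\Sigma$ and has the required asymptotics.

For $x\in\Sigma$ and $0<y\le 1/2$, Lemma~\ref{l:herglotz}(b) gives
\[
M(x+iy)\le C\int_0^y\eta(s)\,\frac{ds}s .
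\]
If $z$ is at distance $d$ from $\Sigma$, with nearest point $x$, then $M(z)\le M(\Re z+id)\le CM(x+id)$. By \eqref{eq:eta}, $M$ is therefore continuous and vanishes on $\Sigma$. It is subharmonic because it is nonnegative and harmonic wherever it is positive. The bounds on $\rho_\Sigma$ follow from Lemma~\ref{l:riesz}.

Finally, $0\le M_\Sigma-M_{\Sigma^{(n)}}\le\sup_{\Sigma^{(n)}}M_\Sigma\to0$. So the Riesz measures converge vaguely, and their limit has no atoms.
\end{proof}

\section{Concentration on Isospectral Tori}\label{sec:torus}

We recall the classical description of the finite-gap potentials with spectrum $\Sigma_N$; see \cite{DMN,MvM} and \cite[Chapter~1]{GH}.

A \emph{divisor} is a collection of points $\mu_j\in[a_j,b_j]$ and signs $s_j=\pm1$, $j\le N$. The two signs are identified at gap edges, so the divisors form a product of $N$ circles. Let $\omega_1,\dots,\omega_N$ be the basis of the space $\{wP: P\text{ a real polynomial},\ \deg P<N\}$ normalized by $\int_{a_j}^{b_j}\omega_l=\delta_{jl}$. The Abel map
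\[
\theta_l=\frac12\sum_js_j\int_{a_j}^{\mu_j}\omega_l(t)\,dt \pmod 1
\]
is a diffeomorphism from the set of divisors onto $\T^N$.

Let $\kappa^N\in\R^N$ be the vector of labels of $\Sigma_N$. For $\theta\in\T^N$, let $(\mu_j(x),s_j(x))$ be the divisor corresponding to $\theta+x\kappa^N$. Then
\begin{equation}\label{eq:trace}
V_{N,\theta}(x)=E_0+\sum_{j\le N}\big(a_j+b_j-2\mu_j(x)\big)
\end{equation}
has spectrum $\Sigma_N$ and diagonal Green function $G(x,x;z)=w(z)\prod_j(z-\mu_j(x))$. Inside its gap, $\mu_j$ obeys the Dubrovin equation
\begin{equation}\label{eq:dubrovin}
\mu_j'(x)=\frac{s_j(x)}{\partial_zG(x,x;\mu_j(x))}.
\end{equation}

It is convenient to work with a primitive of the potential. Define a smooth odd function on $\T^N$ by
\[
W_N(\theta)=\sum_{j\le N}s_jM_N(\mu_j),
\]
and write $G_\theta(z)=w(z)\prod_j(z-\mu_j)$.

\begin{lemma}\label{l:gradient}
We have
\begin{equation}\label{eq:gradient}
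\frac{\partial W_N}{\partial\theta_l}=2\int_{a_l}^{b_l}G_\theta(t)\,dt,
\qquad
V_{N,\theta}(x)=v_N+2\frac{d}{dx}W_N(\theta+x\kappa^N),
\end{equation}
where $v_N=E_0+\sum_{j\le N}(a_j+b_j-2c_j)$. The potentials $V_{N,\theta}$ are bounded and uniformly continuous on $\R$, uniformly in $N$ and $\theta$.
\end{lemma}

\begin{proof}
By continuity, it is enough to check \eqref{eq:gradient} at divisors for which no $\mu_j$ is a gap edge. Put $I_l=\int_{a_l}^{b_l}G_\theta$. The function $(G_\theta-\Phi_N)/w$ is a polynomial of degree less than $N$, and $\Phi_N$ has zero integrals over the gaps. Hence $G_\theta-\Phi_N=\sum_lI_l\omega_l$. Evaluating at $\mu_j$ gives $M_N'(\mu_j)=-\Phi_N(\mu_j)=\sum_lI_l\omega_l(\mu_j)$. Therefore
\[
dW_N=\sum_lI_l\sum_js_j\omega_l(\mu_j)\,d\mu_j=2\sum_lI_l\,d\theta_l .
\]
By \eqref{eq:dubrovin}, the derivative of $W_N$ along the flow is
\[
-\sum_j\frac{\Phi_N(\mu_j)}{G_\theta'(\mu_j)}
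=-\sum_j\operatorname*{Res}_{z=\mu_j}\prod_l\frac{z-c_l}{z-\mu_l}
=\sum_j(c_j-\mu_j).
\]
Together with \eqref{eq:trace}, this proves \eqref{eq:gradient}.

Next, $1/G_\theta'(\mu_j)$ is the mass at $\mu_j$ of the measure associated with the Herglotz function $-1/G_\theta$. It is thus at most $1/|G_\theta(\mu_j+i)|\le C(1+b_j)^{1/2}$. So the $j$th term of \eqref{eq:trace} has a Lipschitz constant independent of $N$ and $\theta$. It is also bounded by $b_j-a_j$, which is summable. The last claim follows.
\end{proof}

We give tori their Euclidean metric and Haar probability measure. If $f:\T^n\to\R$ is $\beta$-Lipschitz, then
\begin{equation}\label{eq:conc}
\|f-\E f\|_{L^2}\le\beta,\qquad \PP\big(|f-\E f|>t\big)\le2e^{-t^2/\beta^2},
\end{equation}
whatever the value of $n$. Indeed, the normal distribution function is $(2\pi)^{-1/2}$-Lipschitz and maps Gaussian measure to Lebesgue measure on $[0,1]$. So \eqref{eq:conc} follows from the Gaussian Poincar\'e and concentration inequalities \cite{Le}.

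\begin{proof}[Proof of Theorem~\ref{t:inverse}]
We may assume that $\Sigma$ has infinitely many gaps. Let $\kappa=(\kappa_l)$ be its sequence of labels. By Lemma~\ref{l:martin}, $\kappa^N_l\to\kappa_l$ for each $l$.

\smallskip
\emph{Step 1: A limit on the infinite torus.} Regard $W_N$ as a function on $\T^\infty$, and let $\E_m$ denote integration over the variables $\theta_l$ with $l>N(m)$. By Lemmas~\ref{l:l2} and~\ref{l:gradient}, $W_N$ is $2\beta_0$-Lipschitz, and it is $2\beta_m$-Lipschitz in the variables with $l>N(m)$. It has mean zero because it is odd.

By the Arzel\`a--Ascoli theorem, we may pass to a subsequence of $N$ along which, for every $m$, the functions $\E_mW_N$ converge uniformly to a function $W^{(m)}$ on $\T^{N(m)}$. The limits inherit both Lipschitz bounds, and $\E_mW^{(m')}=W^{(m)}$ for $m'>m$.

\smallskip
\emph{Step 2: Uniform convergence along almost every orbit.} Put $Z_m=W^{(m+1)}-W^{(m)}$. This function is $4\beta_0$-Lipschitz. Applying \eqref{eq:conc} with the first $N(m)$ variables fixed gives
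\[
\PP\big(|Z_m|>m^{-2}\big)\le2\exp\big(-(2m^2\beta_m)^{-2}\big).
\]
By tameness, for large $m$ the orbit $\{x(\kappa_1,\dots,\kappa_{N(m+1)}):x\in\R\}$ lies in the image of a torus $\T^d$, $d\le(m+1)^A$, under an integer matrix with entries bounded by $\exp((m+1)^A)$. Since $N(m+1)\le C2^m$, this image has an $m^{-2}$-dense subset with at most $\exp(m^{A'})$ points, for some fixed $A'$. Haar measure is translation invariant, so
\[
\PP\Big(\sup_{x\in\R}|Z_m(\theta+x\kappa)|>(1+4\beta_0)m^{-2}\Big)
\le2\exp\big(m^{A'}-(2m^2\beta_m)^{-2}\big).
\]
The right-hand side is summable, because $\beta_m$ decays faster than every power of $m$. By the Borel--Cantelli lemma, for almost every $\theta$ the limit
\[
U_\theta(x)=\lim_{m\to\infty}W^{(m)}(\theta+x\kappa)
\]
exists uniformly in $x\in\R$. It is almost periodic, with frequencies in the group generated by the labels.

\smallskip
\emph{Step 3: The potential.} By \eqref{eq:conc}, both $\|W_N-\E_mW_N\|_{L^2}$ and $\|W^{(m')}-W^{(m)}\|_{L^2}$, $m'>m$, are at most $2\beta_m$. For fixed $x$ and $m$, we also have $(\E_mW_N)(\theta+x\kappa^N)\to W^{(m)}(\theta+x\kappa)$ uniformly in $\theta$. It follows that
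\[
W_N(\theta+x\kappa^N)\to U_\theta(x)\quad\text{in }L^2(d\theta)
\]
for each $x$. After passing to a further subsequence, we can fix a $\theta$ as in Step 2 for which this convergence holds at every rational $x$.

By Lemma~\ref{l:gradient}, we may also assume that $v_N\to v$ and that $V_{N,\theta}$ converges locally uniformly to a bounded, uniformly continuous function $V$. Then \eqref{eq:gradient} gives
\[
\int_0^xV(t)\,dt=vx+2\big(U_\theta(x)-U_\theta(0)\big)
\]
for rational $x$, and hence for all $x$. Since $V$ is uniformly continuous, $V-v$ is a uniform limit of difference quotients of $2U_\theta$. So $V$ is almost periodic with the stated frequencies.

\smallskip
\emph{Step 4: Spectral properties.} Bounded, locally uniform convergence of potentials implies strong resolvent convergence and convergence of the Green functions. Thus $\sigma(H_V)\subseteq\bigcap_N\Sigma_N=\Sigma$, and $G(x,x;\cdot)\in\G(\Sigma)$ for every $x$. The same holds for each element of the hull.

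The boundary values of these Green functions lie on the positive imaginary axis almost everywhere on $\Sigma$. Every neighborhood of a point of $\Sigma$ meets $\Sigma$ in positive measure. So the spectrum equals $\Sigma$ and the potential is reflectionless.

Let $\nu_x$ be the measure of $G(x,x;\cdot)$; it is supported on $\Sigma$. By \cite[Theorem~1.1(a)]{PR}, if a Herglotz function has imaginary boundary values almost everywhere on $\Sigma$, then the singular part of its measure is carried by the points at which $\Sigma$ has Lebesgue density zero. If $\Sigma$ is weakly homogeneous, it contains no such point, and $\nu_x$ is absolutely continuous. The vectors $G(\cdot,x;i)$, $x\in\R$, span a dense subspace of $L^2(\R)$, and their spectral measures are $(1+E^2)^{-1}d\nu_x(E)$. So the spectrum is purely a.c.
\end{proof}

\section{Thick Subsets of Arbitrary Sets}\label{sec:thick}

A \emph{dyadic interval of generation $k\ge0$} is an interval $[i2^{-k},(i+1)2^{-k}]$ with $i\ge0$. A set $S$ \emph{occupies} such an interval $Q$ if $|S\cap Q|>0$, and the \emph{density} of $S$ in $Q$ is $|S\cap Q|/|Q|$.

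The \emph{essential closure} of $S$ is the support of Lebesgue measure restricted to $S$. For closed $S$, it is a subset of $S$ of full measure. To \emph{delete} $Q$ from a closed set $S$ means to replace $S$ by the essential closure of $S\setminus Q$.

Let $d_k^S(x)$ be the density of $S$ in the dyadic interval of generation $k$ containing $x$; this is defined for almost every $x$. Put
\[
D_j^S=2^{-j}\sum_{2^j\le k<2^{j+1}}d_k^S .
\]
This function is constant inside each dyadic interval of generation $2^{j+1}$. We say that $S$ has \emph{property $P(j,\tau)$} if $D_j^S\ge\tau$ almost everywhere on $S$. Notice that
\begin{equation}\label{eq:coarse}
\text{deleting dyadic intervals of generation at most $2^j$ preserves $P(j,\tau)$.}
\end{equation}

\begin{lemma}\label{l:criterion}
Let essentially closed sets $S_n\in\K$ decrease to $S\in\K$, and let $\tau_j\ge\frac12j^{-2}$. Suppose that, for each $j\ge j_0$, the set $S_n$ has property $P(j,\tau_j)$ for all large $n$. Then $S$ is thick and essentially closed, and it has property $P(j,\tau_j)$ for all $j\ge j_0$. If $\limsup\tau_j>0$, then $S$ is weakly homogeneous.
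\end{lemma}

\begin{proof}
Since $D_j^{S_n}\downarrow D_j^S$, the property $P(j,\tau_j)$ passes to $S$. Let $x\in S$. At most two dyadic intervals of generation $2^{j+1}$ contain $x$, and one of them is occupied by every $S_n$. On that interval $D_j^S\ge\tau_j$. Therefore
\[
\sum_{2^j\le k<2^{j+1}}2^k\,\big|S\cap[x-2^{-k},x+2^{-k}]\big|\ge2^j\tau_j .
\]
This shows that $S$ is essentially closed, and it gives the claim about weak homogeneity.

For $r\le2^{-2^{j+1}}$, the left-hand side is at most $4\int_{S\cap(x-1,x+1)}(|t-x|+r)^{-1}dt$. Hence $\Lambda(r)\ge2^j/(8j^2)$ for $2^{-2^{j+2}}<r\le2^{-2^{j+1}}$. In this range $\log\log(1/r)\le j+2$, so $S$ is thick.
\end{proof}

The next proof adapts the usual procedure for extracting a subgraph of large minimum degree from a graph.

\begin{lemma}\label{l:prune}
Let $K\in\K$ and $\varepsilon>0$. There are an integer $j_0$, numbers $\tau_j\ge j^{-2}$ with $\limsup\tau_j>0$, and an essentially closed set $F\subseteq K$ such that $|K\setminus F|<\varepsilon$ and $F$ has property $P(j,\tau_j)$ for every $j\ge j_0$.
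\end{lemma}

\begin{proof}
We may assume that $K$ is essentially closed.

\smallskip
\emph{Step 1: Imposing one property.} Fix $j$ and $0<\tau\le1/16$, and let $S\subseteq K$ be an essentially closed set in $\K$. Delete, one at a time, occupied intervals of generation $2^{j+1}$ on which the function $D_j$ of the current set is less than $\tau$. In each interval $[n,n+1]$ this stops after finitely many steps.

The resulting set $S'$ has property $P(j,\tau)$. By induction over the deletions, it contains, up to null sets, every subset of $S$ with that property. In particular, $S'$ depends monotonically on $S$. We claim that $Y=S\setminus S'$ obeys
\begin{equation}\label{eq:loss}
|Y|\le2\,\big|\{x\in S:D_j^S(x)\le4\tau\}\big| .
\end{equation}
It suffices to work in one interval $[n,n+1]$. There, $\langle S,T\rangle=\int_SD_j^T$ is nonnegative, symmetric, and additive in each argument. Deleting a piece $T$ from the current set $\tilde S$ lowers $\langle\tilde S,\tilde S\rangle$ by at most $2\langle T,\tilde S\rangle\le2\tau|T|$. Therefore
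\[
\int_YD_j^S\le\langle Y,S\rangle+\langle Y,S'\rangle=\langle S,S\rangle-\langle S',S'\rangle\le2\tau|Y| .
\]
By Markov's inequality, $D_j^S\le4\tau$ on at least half of $Y$. This proves \eqref{eq:loss}.

\smallskip
\emph{Step 2: Two bounds on the loss.} If $D_j^S(x)\le4\tau$, then $d_k^S(x)\le8\tau$ for at least half of the $k$ in the sum. For fixed $k$, the intervals in which $S$ has density at most $8\tau\le\frac12$ have total length at most $2|S^c|$. So they carry at most $16\tau|S^c|$ of the measure of $S$. With \eqref{eq:loss}, this gives
\begin{equation}\label{eq:weak}
|Y|\le64\tau|S^c| .
\end{equation}
Next, put $\lambda_j=|\{x\in K:D_j^K(x)\le\frac12\}|$. Then $\lambda_j\le2\int_KD_j^{K^c}$. This tends to zero as $j\to\infty$, because $d_k^{K^c}$ converges in $L^1$ to the indicator of $K^c$. If $D_j^S(x)\le\frac14$, then either $D_j^K(x)\le\frac12$ or $D_j^{K\setminus S}(x)\ge\frac14$. As $\int D_j^{K\setminus S}=|K\setminus S|$, we obtain
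\begin{equation}\label{eq:strong}
|Y|\le2\lambda_j+8|K\setminus S| .
\end{equation}

\smallskip
\emph{Step 3: Imposing all properties.} Choose $j_1<j_2<\cdots$ with $j_i\ge81^i$ and $\lambda_{j_i}\le81^{-i}$. Put $\tau_{j_i}=1/16$, and $\tau_j=j^{-2}$ for all other $j\ge4$.

For $J\ge j_0\ge4$, start from $K$ and apply Step 1 with $(j,\tau_j)$ for $j=J,J-1,\dots,j_0$, in this order. Call the result $F_J$. By \eqref{eq:coarse}, $F_J$ has property $P(j,\tau_j)$ for $j_0\le j\le J$. By monotonicity, $F_J$ decreases with $J$.

Let $x_j$ be the measure removed from $K$ once the index $j$ has been treated, with $x_{J+1}=0$. By \eqref{eq:weak} and \eqref{eq:strong},
\[
x_j\le(1+64j^{-2})x_{j+1}+64j^{-2}|K^c|\quad(j\ne j_i),
\qquad
x_{j_i}\le9x_{j_i+1}+2\cdot81^{-i}.
\]
Since $9^{\#\{i:j_i\le j\}}\le\sqrt j$, it follows that
\[
|K\setminus F_J|\le C\sum_{j\ge j_0}j^{-3/2}+C\sum_{i:\,j_i\ge j_0}9^{-i}.
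\]
For large $j_0$ this is less than $\varepsilon/2$, uniformly in $J$. By Lemma~\ref{l:criterion}, the set $F=\bigcap_JF_J$ has the required properties.
\end{proof}

\section{Stability of Gap Labels}\label{sec:labels}

The set $F$ may be nowhere dense, so we cannot adjust its labels by sliding band edges. Instead, we will delete small dyadic intervals, and we need to know that deletions of every sufficiently small strength are available.

Call $S\in\K$ \emph{admissible} if it is essentially closed and has property $P(j,\frac12j^{-2})$ for all large $j$. By Lemma~\ref{l:criterion}, admissible sets are thick. Let $S$ be admissible, let $B$ be a dyadic interval with $|B|\le1/4$, and let $S_B$ be obtained by deleting $B$ from $S$. By \eqref{eq:coarse}, $S_B$ is admissible. We put
\[
u_B=M_{S_B}-M_S,\qquad e(B)=u_B(-1).
\]
The function $u_B$ is continuous, nonnegative and symmetric. It is harmonic off $S$, vanishes on $S_B\supseteq S\setminus B$, and tends to zero at infinity. In particular, it is subharmonic off $B$.

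Let $g$ be the Green function of $\C\setminus S$ with pole at $-1$. Since $M_S$ is a barrier, $g$ extends continuously by zero to $S$. Its Riesz measure on $S$ is the harmonic measure $\omega$ at $-1$.

\begin{lemma}\label{l:size}
Let $0<\tau<1$. Suppose that $|S\cap B|\ge\tau|B|$, and that $B$ lies in an interval $B'$ with $|B'|\le2|B|/\tau$ and $|S\cap B'|\ge2|B|$. Then
\[
c\tau^2\le\frac{e(B)}{M_S(z_B)g(z_B)}\le C\tau^{-2}.
\]
Moreover, if $B\subseteq[0,R]$ with $R\ge1$, then $M_S(z_B)g(z_B)\ge c|B|^2R^{-4}$.
\end{lemma}

\begin{proof}
We have $e(B)=\int_BM_{S_B}\,d\omega$. Let $Y$ be the set of points of $S\cap B$ at distance at least $\tau|B|/4$ from the endpoints of $B$. Then $|Y|\ge\tau|B|/2$, so $\omega(Y)\ge c\tau g(z_B)$ by Lemma~\ref{l:riesz}. The function $M_{S_B}$ is positive and harmonic both in $\C_+$ and in the disk with diameter $B$. By Harnack's inequality,
\[
M_{S_B}\ge c\tau M_{S_B}(z_B)\ge c\tau M_S(z_B)\quad\text{on }Y.
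\]
This proves the lower bound.

For the upper bound, let $h=\max_BM_{S_B}$. By the maximum principle, $u_B\le h$ everywhere. Also, $u_B$ vanishes on $S_B\cap B'$, which has measure at least $|B|$. For $t\in B$, the Poisson kernel at $t+i|B|$ is at least $c\tau^2/|B|$ on $B'$. Hence $u_B(t+i|B|)\le(1-c\tau^2)h$, and
\[
M_{S_B}(t)\le M_{S_B}(t+i|B|)\le CM_S(z_B)+(1-c\tau^2)h .
\]
Thus $h\le C\tau^{-2}M_S(z_B)$. Since $\omega(B)\le Cg(z_B)$ by Lemma~\ref{l:riesz}, the upper bound follows.

Finally, comparison with the set $[0,\infty)$ shows that $M_S(i)\ge c$ and $g(i)\ge c$. The last claim now follows from \eqref{eq:harnack}.
\end{proof}

\begin{lemma}\label{l:transfer}
Let $R\ge1+2|S^c|$ and $0<d\le1$. Suppose that $B$ lies in an interval $Q\subseteq[0,R]$, at distance at least $d$ from the endpoints of $Q$. Then $\nu=\rho_{S_B}-\rho_S$ is nonnegative off $B$, and
\[
\nu(Q)\ge-Cd^{-2}R^3e(B),\qquad \nu([0,R])\le-cR^{-1}e(B).
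\]
\end{lemma}

\begin{proof}
We have $\nu=\frac1{2\pi}\Delta u_B$, which is nonnegative off $B$. By Harnack's inequality in $\C\setminus[0,\infty)$, the value $u_B(i)$ is comparable to $e(B)$.

Choose a smooth function $\phi:\C\to[0,1]$ which equals $1$ on $B$, is supported within distance $d$ of $B$, and obeys $|\Delta\phi|\le Cd^{-2}$. Using Lemma~\ref{l:riesz} for the interval $[-R,R]$, and then \eqref{eq:harnack}, we get
\[
\nu(Q)\ge\int\phi\,d\nu=\frac1{2\pi}\int u_B\,\Delta\phi\,dA\ge-Cd^{-2}R^2u_B(2iR)\ge-Cd^{-2}R^3e(B).
\]

Now let $I=[3R,4R]$, and let $\psi\ge0$ be smooth, compactly supported, and equal to $1$ near $0$. For large $T$,
\[
\nu([0,R])+\nu(I)\le\int\psi(z/T)\,d\nu(z)=\frac1{2\pi}\int u_B(Tz)\,\Delta\psi(z)\,dA(z).
\]
The right-hand side tends to zero as $T\to\infty$, so $\nu([0,R])\le-\nu(I)$. The function $u_B$ is subharmonic in $\Omega_I$ and vanishes on $S\cap I$, which has measure at least $R/2$. By Lemma~\ref{l:riesz} and \eqref{eq:harnack}, $\nu(I)\ge cu_B(z_I)\ge cR^{-1}e(B)$.
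\end{proof}

\section{Proof of Theorem~\ref{t:main}}\label{sec:proof}

All the tools are now in place. The argument runs as follows:
\begin{itemize}
\item Lemma~\ref{l:prune} replaces $K$ by a thick subset.
\item At each of a sequence of scales, we assign to the dyadic intervals target masses in $\Gamma$, slightly below their Martin measures.
\item Lemmas~\ref{l:size} and~\ref{l:transfer} allow us to approach the targets through deletions that are too sparse to affect thickness.
\item The limiting set has tame labels in $\Gamma$, so Theorem~\ref{t:inverse} applies.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{t:main}]
After adding a constant to the potential, we may assume that $K\in\K$. We may also assume $\varepsilon\le1$. Let $F$, $j_0$ and $\tau_j$ be given by Lemma~\ref{l:prune}, applied with $\varepsilon/2$. Every set below has complement of measure at most $|K^c|+1$, so the constants $C$ and $c$ are uniform. We increase $j_0$ so that the finitely many inequalities below which require $j$ to be large hold for all $j\ge j_0$.

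At stage $j\ge j_0$, write
\[
m=2^j,\qquad \delta_j=2^{-200m},
\]
and fix $\gamma_j\in\Gamma\cap[\delta_j/2,\delta_j]$. The \emph{cells} of stage $j$ are the $4^m$ dyadic intervals of generation $m$ in $[0,2^m]$. Each cell of stage $j-1$ is a union of $2^{m/2}$ cells of stage $j$.

Starting from $S_{j_0-1}=F$, we will construct sets $S_j\subseteq S_{j-1}$, and a \emph{target} $t(Q)$ for each cell $Q$ of stage $j$, with the following properties.
\begin{enumerate}[\rm(i)]
\item $S_j$ is obtained from $S_{j-1}$ by deleting at most $2^{17m}$ dyadic intervals of generation at least $40m$. No two of them lie in the same dyadic interval of generation $20m$.
\item Each $t(Q)$ is an integer combination of $\gamma_{j_0},\dots,\gamma_j$, and the absolute values of the coefficients have sum at most $2^{201m}$. If $j>j_0$, the target of a cell of stage $j-1$ is the sum of the targets of the cells of stage $j$ inside it.
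\item If $S_j$ occupies $Q$, then $\delta_j\le\rho_{S_j}(Q)-t(Q)\le2\delta_j$. Otherwise, $t(Q)=0$.
\end{enumerate}

\smallskip
\emph{Step 1: Deletions as in {\rm(i)} preserve thickness.} Consider a non-dyadic point $x$ which survives stage $j$. The deletions of that stage have total length at most $2^{-23m}$. So they lower $d_k(x)$ by at most $2^{-3m}$ for each $k\le20m$.

For $k>20m$, at most one deleted interval is relevant. If its generation is $n$, it lowers $d_k(x)$ by at most $2^{k-n}$ when $k<n$, and not at all when $k\ge n$. These losses have sum at most $1$, and they affect $D_i(x)$ only if $j<i$.

Summing over all stages, we find that $2^iD_i(x)$ drops by at most $i+1\le2^i\tau_i/2$. Thus every set that arises, including those in the middle of a stage, has property $P(i,\tau_i/2)$ for all $i\ge j_0$. In particular, all these sets are admissible.

\smallskip
\emph{Step 2: Choice of targets.} Suppose that the stages before $j$ are complete. For the current set $S$, initially $S_{j-1}$, call $\ex(Q)=\rho_S(Q)-t(Q)$ the \emph{excess} of the cell $Q$.

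Unoccupied cells have no mass, and we give them target $0$. If $j>j_0$, mark one occupied cell of stage $j$ inside each occupied cell of stage $j-1$. To each unmarked occupied cell, assign a target in $\gamma_j\Z$ such that $\delta_j\le\ex(Q)\le2\delta_j$. The targets of the marked cells are then determined by the additivity in (ii).

By (iii) for stage $j-1$, the excess of a marked cell lies between $\delta_{j-1}-2^{m/2}\cdot2\delta_j\ge\delta_j$ and $2\delta_{j-1}$. Since $\rho_S(Q)\le C$, the coefficient sums are at most $2^{201m/2}+C2^{m/2}/\delta_j\le2^{201m}$. So (ii) holds. The total excess $X=\sum_Q\ex(Q)$ satisfies
\begin{equation}\label{eq:X}
X\le4^m\cdot2\delta_{j-1}\le2^{-85m}.
\end{equation}

\smallskip
\emph{Step 3: Places for deletion.} By Step 1, $S_{j-1}$ has property $P(j,4/m)$. Hence each occupied cell $Q$ contains a dyadic interval $Q^*$ of generation less than $2m$ in which $S_{j-1}$ has density at least $4/m$.

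A \emph{site} of $Q$ is a dyadic interval of generation $20m$ in $Q^*$ which is at distance at least $|Q^*|/m$ from the endpoints of $Q^*$, and in which the density is at least $1/m$. The sites have total length at least $|Q^*|/m$. So there are at least $2^{17m}$ of them. They are at distance at least $2^{-3m}$ from the endpoints of $Q$.

By repeatedly passing to the denser half, we find in each site a chain $B_{20m}\supset B_{20m+1}\supset\cdots$, where $B_n$ has generation $n$ and density at least $1/m$.

Suppose that nothing has yet been deleted from this site during stage $j$, and compute $e(B_n)$ with respect to the current set $S$. For $n\ge40m$, Lemma~\ref{l:size} applies with $\tau=1/m$, $B=B_n$, $B'=B_{n-j-1}$ and $R=2^m$. By Harnack's inequality, $M_Sg$ takes comparable values at $z_{B_n}$ and $z_{B_{n+1}}$, and these values tend to zero as $n\to\infty$. Therefore
\begin{equation}\label{eq:chain}
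e(B_{40m})\ge2^{-85m},\qquad e(B_{n+1})\ge cm^{-4}e(B_n),\qquad \lim_{n\to\infty}e(B_n)=0 .
\end{equation}

\smallskip
\emph{Step 4: Reduction of the excess.} Suppose that some cell has excess greater than $2\delta_j$. Let $Q$ be a cell of largest excess, so that $\ex(Q)\ge4^{-m}X$. Choose an unused site of $Q$, and let $n\ge40m$ be minimal with $e(B_n)\le2^{-11m}\ex(Q)$. By \eqref{eq:X} and \eqref{eq:chain}, we have $n>40m$. Hence
\[
2^{-14m}X\le2^{-12m}\ex(Q)\le e(B_n)\le2^{-11m}\ex(Q).
\]
Delete $B_n$, and apply Lemma~\ref{l:transfer} with $R=2^m$ and $d=2^{-3m}$. We find that:
\begin{itemize}
\item the excess of $Q$ drops by at most $C2^{9m}e(B_n)\le\ex(Q)/2$, so it stays above $\delta_j$;
\item the excess of no other cell drops;
\item $X$ drops by at least $c2^{-m}e(B_n)\ge2^{-16m}X$, so \eqref{eq:X} persists.
\end{itemize}
The set of occupied cells does not change, since most of the measure of $S$ in the site remains.

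We repeat this for as long as some excess exceeds $2\delta_j$. Initially $X\le1$, and $X>2\delta_j$ while the process continues. So it stops after at most $200m\cdot2^{16m}<2^{17m}$ deletions. In particular, unused sites never run out. The final set $S_j$ satisfies (i) and (iii), which completes the induction.

\smallskip
\emph{Step 5: The limit.} Let $\Sigma=\bigcap_jS_j$. By (i), $|F\setminus\Sigma|\le\sum_{j\ge j_0}2^{-23\cdot2^j}<\varepsilon/2$. Thus $|K\setminus\Sigma|<\varepsilon$. By Step 1 and Lemma~\ref{l:criterion}, $\Sigma$ is thick and weakly homogeneous.

If $Q$ is a cell of stage $j$ and $i\ge j$, then (ii) and (iii) give
\[
|\rho_{S_i}(Q)-t(Q)|\le4^{2^i}\cdot2\delta_i,
\]
which tends to zero as $i\to\infty$. By Lemma~\ref{l:martin}, $\rho_\Sigma(Q)=t(Q)$.

Finally, given a large integer $q$, choose $j$ with $q\le m=2^j<2q$. The closure of a gap of $\Sigma$ of order at most $q$ contains an endpoint of a cell of stage $j$. Its label is therefore a sum of at most $4^m$ targets of that stage. By (ii), it is an integer combination of $\gamma_{j_0},\dots,\gamma_j$ with coefficients bounded by $2^{203m}\le2^{406q}$. Hence the labels of $\Sigma$ are tame, and they all belong to $\Gamma$. Theorem~\ref{t:inverse} now provides the required potential, with $\sigma(H_V)=\Sigma$.
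\end{proof}

\begin{thebibliography}{99}

\bibitem{Av} A.~Avila, On the Kotani--Last and Schr\"odinger conjectures, \emph{J. Amer. Math. Soc.} \textbf{28} (2015), 579--616.

\bibitem{ALSZ} A.~Avila, Y.~Last, M.~Shamis, Q.~Zhou, On the abominable properties of the almost Mathieu operator with well approximated frequencies, \emph{Duke Math. J.} \textbf{173} (2024); arXiv:2110.07974.

\bibitem{Ca} L.~Carleson, On $H^\infty$ in multiply connected domains, in \emph{Conference on Harmonic Analysis in Honor of Antoni Zygmund}, Wadsworth, 1983, 349--372.

\bibitem{DLS} D.~Damanik, L.~Li, N.~Strungaru, Almost periodicity properties arising from the Sodin--Yuditskii theory, arXiv:2610.36403.

\bibitem{DY} D.~Damanik, P.~Yuditskii, Counterexamples to the Kotani--Last conjecture for continuum Schr\"odinger operators via character-automorphic Hardy spaces, \emph{Adv. Math.} \textbf{293} (2016), 738--781.

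\bibitem{DMN} B.~A.~Dubrovin, V.~B.~Matveev, S.~P.~Novikov, Non-linear equations of Korteweg--de Vries type, finite-zone linear operators, and Abelian varieties, \emph{Russian Math. Surveys} \textbf{31} (1976), 59--146.

\bibitem{EL} B.~Eichinger, M.~Luki\'c, Stahl--Totik regularity for continuum Schr\"odinger operators, arXiv:2001.00875.

\bibitem{FL} J.~Fillman, M.~Lukic, Spectral homogeneity of limit-periodic Schr\"odinger operators, \emph{J. Spectr. Theory} \textbf{7} (2017), 387--406.

\bibitem{GH} F.~Gesztesy, H.~Holden, \emph{Soliton Equations and Their Algebro-Geometric Solutions, Vol.~I}, Cambridge University Press, 2003.

\bibitem{GY} F.~Gesztesy, P.~Yuditskii, Spectral properties of a class of reflectionless Schr\"odinger operators, \emph{J. Funct. Anal.} \textbf{241} (2006), 486--527.

\bibitem{Le} M.~Ledoux, \emph{The Concentration of Measure Phenomenon}, American Mathematical Society, 2001.

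\bibitem{MvM} H.~P.~McKean, P.~van Moerbeke, The spectrum of Hill's equation, \emph{Invent. Math.} \textbf{30} (1975), 217--274.

\bibitem{PT} L.~A.~Pastur, V.~A.~Tkachenko, Spectral theory of a class of one-dimensional Schr\"odinger operators with limit-periodic potentials, \emph{Trudy Moskov. Mat. Obshch.} \textbf{51} (1988), 114--168.

\bibitem{PR} A.~Poltoratski, C.~Remling, Reflectionless Herglotz functions and Jacobi matrices, \emph{Comm. Math. Phys.} \textbf{288} (2009), 1007--1021; arXiv:0805.4439.

\bibitem{SZ} R.~Salem, A.~Zygmund, Some properties of trigonometric series whose terms have random signs, \emph{Acta Math.} \textbf{91} (1954), 245--301.

\bibitem{SY} M.~Sodin, P.~Yuditskii, Almost periodic Sturm--Liouville operators with Cantor homogeneous spectrum, \emph{Comment. Math. Helv.} \textbf{70} (1995), 639--658.

\bibitem{To} V.~Totik, Polynomial inverse images and polynomial inequalities, \emph{Acta Math.} \textbf{187} (2001), 139--160.

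\bibitem{VY} A.~Volberg, P.~Yuditskii, Kotani--Last problem and Hardy spaces on surfaces of Widom type, \emph{Invent. Math.} \textbf{197} (2014), 683--740.

\end{thebibliography}

\end{document}
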